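# Fermi surfaces at the bottom of the spectrum of periodic magnetic Laplacians

Claude

*Autonomous unpublished manuscript*

**Abstract.** N. Filonov and I. Kachkovskiy proved that every band function of a periodic second order elliptic operator in the plane, with a variable metric and with electric and magnetic potentials, attains its extreme values at finitely many quasimomenta. They left open whether this persists in higher dimensions.

We show that it fails in every dimension $d\ge3$, already at the bottom of the spectrum of a magnetic Laplacian with the flat metric. For the helical field in $\mathbb R^3$ we find the exact strength above which the minimum is attained on a circle. There the Liouville theorem fails, and an arbitrarily weak well binds infinitely many states.

The failure turns out to be universal. Up to isomorphism, every non-empty compact real algebraic set, and thus every closed manifold, is the set of minimizing quasimomenta of a magnetic Laplacian on some $\mathbb R^d$ whose vector potential is a trigonometric polynomial.

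## 1. Introduction

Much of the behavior of a periodic elliptic operator near an edge of its spectrum is governed by the set of quasimomenta at which this edge is attained, i.e., by the real Fermi surface of the edge. Effective masses, Green's function asymptotics, and counts of impurity levels are usually derived under the assumption that this set is finite (see the survey [Ku]). P. Kuchment and Y. Pinchover [KP] showed that its finiteness is equivalent to the Liouville property, that is, to finite dimensionality of the spaces of polynomially growing solutions.

For the operator $-\Delta+V$, the bottom of the spectrum is attained at a single non-degenerate point, as was shown by W. Kirsch and B. Simon [KS]. At internal gap edges, generic simplicity is due to F. Klopp and J. Ralston [KR]. Generic finiteness and non-degeneracy have recently been established in all dimensions by Z. Tao and M. Yang [TY]. With a magnetic potential, even the bottom is more delicate. R. Shterenberg proved that it is non-degenerate for small potentials [S2], and found a planar example with a degenerate, although isolated, minimum [S1].

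The basic result that requires neither genericity nor smallness belongs to N. Filonov and I. Kachkovskiy [FK]. It concerns periodic operators
$$(-i\nabla-A)^*g\,(-i\nabla-A)+V \tag{1.1}$$
in $\mathbb R^2$, and states that the global extrema of all band functions are attained on finite sets. Their technique is specific to the plane, and they pointed out the difficulty of extending the theorem beyond dimension two. Non-isolated extrema were known on discrete graphs [FK, Section 7]. They were also constructed on quantum graphs by G. Berkolaiko and M. Kha [BK], where the extremal curves are moduli spaces of planar polygons.

This work answers the question for the class (1.1) in the negative in every dimension $d\geq3$, and shows how far the failure goes. Our three-dimensional example is the Laplacian in a helical magnetic field. This operator is not new. Its reduction to the Mathieu equation, and the resulting rotational degeneracy, appear in the theory of chiral smectics of S. Renn and T. Lubensky [RL] (see [HK] for bounded domains). We determine its Fermi surface rigorously for all field strengths.

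The main result is that the Fermi surface at the bottom of the spectrum can be any compact real algebraic set, with prescribed vanishing of the band function along it. The statement is in the spirit of the universality theorems for linkages of M. Kapovich and J. Millson [KM], but the proof is different. When the vector potential does not depend on some of the variables, the dual quasimomenta enter the fiber operator as Fourier coefficients of a potential on a torus. Translations of that torus produce a whole torus of minima. The kinetic energy supplies an adjustable quadratic polynomial, which we use to cut out the desired subset.

Section 2 collects the necessary background, and Section 3 formulates the results. They are proved in Section 4 and illustrated in Section 5. Two technical lemmas are postponed to Section 6. Section 7 contains final remarks, including what is left open.

## 2. Preliminaries

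### 2.1. Periodic magnetic Laplacians

We write $D=-i\nabla$ and $\mathbb T^m=\mathbb R^m/2\pi\mathbb Z^m$. Integrals over tori are taken with respect to the normalized Haar measure. The notation $f\asymp g$ means that $cg\le f\le Cg$ for some constants $c,C>0$.

Let $\Gamma\subset\mathbb R^d$ be a lattice with dual lattice $\Gamma^*$, and let $A$ be a smooth real $\Gamma$-periodic vector field. The Floquet transform decomposes the **magnetic Laplacian** $H=(D-A)^2$ into the direct integral of the operators
$$H(k)=(D+k-A)^2\quad\text{in }L^2(\mathbb R^d/\Gamma),\qquad k\in\mathbb R^d/\Gamma^*.$$
Their eigenvalues $\lambda_1(k)\le\lambda_2(k)\le\dots$ are the **band functions**. These are continuous, and the spectrum of $H$ is the union of their ranges [Ku, RS]. We put $\lambda_*=\inf\sigma(H)$ and call
$$F(H)=\{k\in\mathbb R^d/\Gamma^*:\ \lambda_1(k)=\lambda_*\}$$
the **Fermi surface at the bottom of the spectrum**.

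We use the following standard facts [RS]. For a smooth real function $U$ on $\mathbb T^m$, the lowest eigenvalue of $-\Delta+U$ is simple, and it is the only eigenvalue with a positive eigenfunction. If $U$ depends polynomially on finitely many real parameters, this eigenvalue and the normalized positive eigenfunction (the **ground state**) are analytic in the parameters.

### 2.2. Potentials that depend on a part of the variables

All our operators have the following form:
$$\mathbb R^d=\mathbb R^m_x\times\mathbb R^N_y,\qquad A(x,y)=(0,a(x)),\qquad \Gamma=2\pi\mathbb Z^m\times\Lambda. \tag{2.1}$$
Here $a:\mathbb T^m\to\mathbb R^N$ is smooth and $\Lambda\subset\mathbb R^N$ is any lattice. Write $k=(\xi,\eta)$ accordingly. Expanding in Fourier series in $y$, we get
$$H(\xi,\eta)\cong\bigoplus_{\gamma\in\Lambda^*}K(\xi,\eta+\gamma),\qquad K(\xi,\eta)=(D_x+\xi)^2+|\eta-a(x)|^2\ \text{ in }L^2(\mathbb T^m). \tag{2.2}$$
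Let $e(\xi,\eta)$ be the lowest eigenvalue of $K(\xi,\eta)$, and let $e(\eta)=e(0,\eta)$.

**Lemma 2.1.**

(a) *Locally uniformly in $\eta$, one has $e(\xi,\eta)-e(\eta)\asymp\operatorname{dist}(\xi,\mathbb Z^m)^2$.*

(b) *The set $M$ of minimum points of $e(\eta)$ is compact and non-empty. Moreover, $\lambda_*=\min e$, and $F(H)$ is the image of $\{0\}\times M$ in $\mathbb R^d/\Gamma^*$.*

(c) *Let $M\subset\{|\eta|<R\}$. If all non-zero vectors of $\Lambda^*$ are sufficiently long, then the set $\{|\xi|<1/2,\ |\eta|<R\}$ projects injectively into $\mathbb R^d/\Gamma^*$, one has $\lambda_1=e$ on it, and $\min\lambda_2>\lambda_*$.*

*Proof.* We use the ground state substitution, as in [KS]. If $\psi$ is the ground state of $K(0,\eta)$, then
$$\big((K(\xi,\eta)-e(\eta))\psi w,\psi w\big)=\int\psi^2|(D+\xi)w|^2 .$$
Hence
$$(\min\psi/\max\psi)^2\operatorname{dist}(\xi,\mathbb Z^m)^2\le e(\xi,\eta)-e(\eta)\le\operatorname{dist}(\xi,\mathbb Z^m)^2,$$
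where the upper bound comes from $w=e^{i\nu\cdot x}$, $\nu\in\mathbb Z^m$. This is (a). We also have
$$(|\eta|-\|a\|_\infty)_+^2\le e(\xi,\eta)\le m/4+(|\eta|+\|a\|_\infty)^2 .$$
Together with (a) and (2.2), this gives (b).

The same bounds show that, under the assumptions of (c), all summands in (2.2) with $\gamma\ne0$ lie strictly above $e(\xi,\eta)$ when $|\eta|<R$. Thus $\lambda_1=e$ there, and $\lambda_1(k)$ is simple for $k\in F(H)$. So $\lambda_2>\lambda_*$ everywhere, and compactness finishes the proof. $\square$

### 2.3. The Mathieu operator

Let $\omega(s)$ be the lowest eigenvalue of $-\partial_x^2-2s\cos x$ on $\mathbb T$. It is an even analytic function of $s\in\mathbb R$, so $g(\sigma):=\omega(\sqrt\sigma)$ is analytic on $[0,\infty)$.

**Lemma 2.2.** *One has $g(0)=0$, $g'(0)=-2$, and $g''(\sigma)>0$ for $\sigma>0$. In particular, $\omega(s)\ge-2s^2$.*

The proof is given in Section 6.1.

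### 2.4. Real algebraic sets

A **real algebraic set** is the zero set of a real polynomial in some $\mathbb R^p$. Two such sets are **isomorphic** if there is a bijection between them which, together with its inverse, is given by rational functions with non-vanishing denominators [BCR]. We regard $\mathbb T^n$ as an algebraic subset of $\mathbb R^{2n}$ with coordinates $\cos z_j,\sin z_j$. Its algebraic subsets are then the zero sets of trigonometric polynomials.

**Lemma 2.3.** *Every compact real algebraic set is isomorphic to an algebraic subset of some torus $\mathbb T^n$.*

The proof is given in Section 6.2.

## 3. The main results

### 3.1. Dimension three

For $b>0$, consider in $\mathbb R^3$ the operator
$$H_b=(D_1-b\cos x_3)^2+(D_2-b\sin x_3)^2+D_3^2 .$$
It has the form (2.1) with $x=x_3$, $y=(x_1,x_2)$, $\xi=k_3$, and $\eta=(k_1,k_2)$. The lattice $\Lambda\subset\mathbb R^2$ is arbitrary.

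**Theorem 3.1.**

(a) *If $b\le1/\sqrt2$, then $F(H_b)=\{0\}$.*

(b) *If $b>1/\sqrt2$, there is $r>0$ such that $F(H_b)$ is the image of the circle*
$$\mathcal C=\{k_1^2+k_2^2=r^2,\ k_3=0\}.$$
*Near this circle, $e(k)-\lambda_*\asymp\operatorname{dist}(k,\mathcal C)^2$.*

**Corollary 3.2.** *For every $d\ge3$ there is a periodic magnetic Laplacian in $\mathbb R^d$ with a real analytic potential for which $F(H)$ is infinite. The equation $Hu=\lambda_*u$ has an infinite dimensional space of bounded solutions.*

Thus, neither the finiteness theorem of [FK] nor the Liouville theorem derived from it there extends beyond the plane. The effect on localized perturbations is also drastic. Recall that a sufficiently weak well creates no eigenvalues for $-\Delta$ in $\mathbb R^3$.

**Theorem 3.3.** *Let $b>1/\sqrt2$, and let $W\ge0$ be a bounded compactly supported function on $\mathbb R^3$ that is positive on a set of positive measure. Then $H_b-W$ has infinitely many eigenvalues below $\lambda_*$.*

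### 3.2. Prescribed Fermi surfaces

Our principal result prescribes both the Fermi surface and the behavior of the band function near it.

**Theorem 3.4.** *Let $P:\mathbb T^n\to\mathbb R^q$ be a trigonometric polynomial whose zero set $Z$ is non-empty. There exist a periodic magnetic Laplacian $H=(D-A)^2$ in some $\mathbb R^d$, with $A$ a trigonometric polynomial, and an isomorphism $\iota$ of $\mathbb T^n$ onto an algebraic subset of $\mathbb R^d$, with the following properties.*

(a) *A neighborhood of $\iota(\mathbb T^n)$ projects injectively into $\mathbb R^d/\Gamma^*$. With this identification, $F(H)=\iota(Z)$.*

(b) *For $k$ near $\iota(\mathbb T^n)$,*
$$\lambda_1(k)-\lambda_*\asymp\min_{z\in\mathbb T^n}\big(|k-\iota(z)|^2+|P(z)|^2\big). \tag{3.1}$$

(c) $\min\lambda_2>\lambda_*$.

**Theorem 3.5.**

(a) *Every non-empty compact real algebraic set is isomorphic to $F(H)$ for an operator $H$ as in Theorem 3.4.*

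(b) *Every non-empty closed smooth manifold is diffeomorphic to such an $F(H)$. One can arrange in addition that $\lambda_1(k)-\lambda_*\asymp\operatorname{dist}(k,F(H))^2$.*

The estimate (3.1) also determines the order of the **integrated density of states**
$$\mathcal N(\lambda)=(2\pi)^{-d}\sum_j\operatorname{vol}\{k\in\mathbb R^d/\Gamma^*:\lambda_j(k)\le\lambda\}$$
at the edge.

**Corollary 3.6.** *In the setting of Theorem 3.4, put $v(\varepsilon)=\operatorname{vol}\{z\in\mathbb T^n:|P(z)|^2\le\varepsilon\}$. There are $c,C>0$ such that, for small $\varepsilon>0$,*
$$c\,\varepsilon^{(d-n)/2}v(c\varepsilon)\le\mathcal N(\lambda_*+\varepsilon)\le C\varepsilon^{(d-n)/2}v(C\varepsilon).$$

## 4. Proofs of the main results

### 4.1. Proofs of Theorem 3.1 and Corollary 3.2

If $\eta=|\eta|(\cos\varphi,\sin\varphi)$, then
$$K(0,\eta)=-\partial_x^2-2b|\eta|\cos(x-\varphi)+|\eta|^2+b^2.$$
Therefore
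$$e(\eta)=b^2+b^{-2}\sigma+g(\sigma),\qquad\sigma=b^2|\eta|^2 .$$
This function of $\sigma$ tends to infinity and is strictly convex by Lemma 2.2. Its derivative at $\sigma=0$ equals $b^{-2}-2$. For $b\le1/\sqrt2$, its only minimum point is $\sigma=0$. For $b>1/\sqrt2$, it has a unique minimum point $\sigma_0>0$, which is non-degenerate. Theorem 3.1 now follows from Lemma 2.1, with $r=\sqrt{\sigma_0}/b$.

Let $b>1/\sqrt2$, and let $\psi$ be the ground state of the Mathieu operator with $s=br$. The functions
$$u_\varphi(x)=e^{ir(x_1\cos\varphi+x_2\sin\varphi)}\psi(x_3-\varphi),\qquad\varphi\in\mathbb T, \tag{4.1}$$
are bounded, linearly independent solutions of $H_bu=\lambda_*u$.

For $d>3$, we take $H_b+D_4^2+\dots+D_d^2$. This adds $k_4^2+\dots+k_d^2$ to $e$, and so changes neither $\lambda_*$ nor the circle of minima. The corollary follows. $\square$

### 4.2. Proof of Theorem 3.3

We use a variational argument of the type known for symbols that attain their minimum on a hypersurface; see K. Pankrashkin [P]. In our case the codimension is two, so a logarithmic cut-off is needed.

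For $k$ near $\mathcal C$, the eigenvalue $e(k)$ of $K(k)$ is simple. Let $p_k$ be its normalized eigenfunction with $\int p_k>0$, which depends continuously on $k$. For a bounded function $G$ supported near $\mathcal C$, put
$$u(x)=\int G(k)e^{ik\cdot x}p_k(x_3)\,dk .$$
The Fourier transform in $(x_1,x_2)$ and the Floquet transform in $x_3$ give
$$\big((H_b-\lambda_*)u,u\big)=(2\pi)^3\int(e(k)-\lambda_*)|G(k)|^2dk. \tag{4.2}$$

We use the coordinates $\varphi$ and $\rho=(|\eta|-r,\xi)\in\mathbb R^2$ near $\mathcal C$. Take $G=f(\varphi)w_\delta(\rho)$, where $f$ is a trigonometric polynomial and
$$w_\delta(\rho)=\frac{\mathbf 1_{\{\delta^2<|\rho|<\delta\}}}{2\pi\log(1/\delta)\,|\rho|^2}.$$
Then $\int w_\delta\,d\rho=1$ and $\int|\rho|^2w_\delta^2\,d\rho=(2\pi\log(1/\delta))^{-1}$. By Theorem 3.1(b), the expression (4.2) is $O(\|f\|^2/\log(1/\delta))$. Furthermore, as $\delta\to0$, the function $u$ converges locally uniformly to
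$$U_f=r\int_0^{2\pi}f(\varphi)u_\varphi\,d\varphi ,$$
with $u_\varphi$ from (4.1).

The function $U_f$ is real analytic. For fixed $x_3$, it is the Fourier transform of a measure on a circle, and this measure is non-zero if $f\ne0$, since $\psi>0$. Hence $\int W|U_f|^2>0$ for $f\ne0$.

Let $f$ range over any finite dimensional space. For small $\delta$, the form $((H_b-W-\lambda_*)u,u)$ is then negative definite in $f$. Since $W$ is relatively compact, the essential spectrum of $H_b-W$ starts at $\lambda_*$. The min-max principle completes the proof. $\square$

### 4.3. A torus of minima

Let $S\subset\mathbb Z^n\setminus\{0\}$ be a finite set containing the standard basis vectors $e_1,\dots,e_n$. For $t=(t_\alpha)\in\mathbb C^S$, consider on $\mathbb T^n$ the operator
$$h(t)=-\Delta-2\operatorname{Re}\sum_{\alpha\in S}\bar t_\alpha e^{i\alpha\cdot x},$$
and denote its lowest eigenvalue by $\mu(t)$. A translation of $x$ shows that $\mu$ is invariant under the action $t_\alpha\mapsto e^{i\alpha\cdot z}t_\alpha$ of $z\in\mathbb T^n$. For $r\in(0,\infty)^S$, the orbit of $r$ is the embedded torus
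$$\mathcal O_r=\{t(z):z\in\mathbb T^n\},\qquad t(z)=(r_\alpha e^{i\alpha\cdot z})_{\alpha\in S}.$$

We first show that, for fixed moduli $|t_\alpha|$, the phases lock onto this orbit.

**Lemma 4.1.** *Let $r\in(0,\infty)^S$ and $t_\alpha=r_\alpha e^{i\theta_\alpha}$. Then $\mu(t)\ge\mu(r)$, with equality if and only if $t\in\mathcal O_r$. The kernel of the Hessian of $\theta\mapsto\mu(t)$ at $\theta=0$ is $\{(\alpha\cdot z)_{\alpha\in S}:z\in\mathbb R^n\}$.*

*Proof.* In terms of Fourier coefficients,
$$(h(t)u,u)=\sum_\nu|\nu|^2|\hat u_\nu|^2-2\operatorname{Re}\sum_{\alpha,\nu}\bar t_\alpha\hat u_\nu\overline{\hat u_{\nu+\alpha}} .$$
For $t=r$, replacing $\hat u_\nu$ by $|\hat u_\nu|$ does not increase this form. So the Fourier coefficients $v_\nu$ of the ground state of $h(r)$ are non-negative. They satisfy
$$(|\nu|^2-\mu(r))v_\nu=\sum_\alpha r_\alpha(v_{\nu+\alpha}+v_{\nu-\alpha}). \tag{4.3}$$
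If one of them vanished, then so would its neighbors, and hence all of them. Thus $v_\nu>0$ for all $\nu$.

Let $u$ be the ground state of $h(t)$, and write $\hat u_\nu=v_\nu w_\nu$. Multiplying (4.3) by $v_\nu|w_\nu|^2$ and summing over $\nu$, we obtain
$$\mu(t)-\mu(r)=\sum_{\alpha,\nu}r_\alpha v_\nu v_{\nu+\alpha}\big|e^{-i\theta_\alpha}w_\nu-w_{\nu+\alpha}\big|^2\ge0. \tag{4.4}$$
All series involved converge absolutely, since $u\in H^1$.

In the case of equality, $w_{\nu+\alpha}=e^{-i\theta_\alpha}w_\nu$ for all $\alpha$ and $\nu$. Put $z_j=\theta_{e_j}$. Then $w_\nu=w_0e^{-i\nu\cdot z}$ with $w_0\ne0$, and so $e^{i\theta_\alpha}=e^{i\alpha\cdot z}$. The converse follows from invariance.

Now let $\theta=\varepsilon\vartheta$. For each $\nu$ we have $w_\nu=1+\varepsilon\dot w_\nu+O(\varepsilon^2)$. Keeping a single term in (4.4) gives
$$\frac12\frac{d^2\mu}{d\varepsilon^2}\Big|_{\varepsilon=0}\ge r_\alpha v_\nu v_{\nu+\alpha}\,|\dot w_\nu-\dot w_{\nu+\alpha}-i\vartheta_\alpha|^2 .$$
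If the left hand side vanishes, then $\dot w_{\nu+\alpha}-\dot w_\nu=-i\vartheta_\alpha$ for all $\alpha$ and $\nu$. This forces $\vartheta_\alpha=\alpha\cdot z$ with $z_j=\vartheta_{e_j}$. Conversely, such vectors lie in the kernel by invariance. $\square$

**Lemma 4.2.** *There exist $\kappa,r\in(0,\infty)^S$ such that the function*
$$G_\kappa(t)=\sum_{\alpha\in S}\kappa_\alpha|t_\alpha|^2+\mu(t)$$
*attains its minimum exactly on $\mathcal O_r$. Near this orbit, $G_\kappa(t)-\min G_\kappa\asymp\operatorname{dist}(t,\mathcal O_r)^2$.*

*Proof.* **Step 1.** We first make sure that no coordinate of a minimum point vanishes. Since $\mu(t)\ge-2\sum|t_\alpha|$, we have
$$G_\kappa(t)\ge\sum_\alpha\big(\kappa_\alpha|t_\alpha|^2-2|t_\alpha|\big).$$
In particular, the minimum exists. Fix a smooth normalized function $u$, concentrated near $0\in\mathbb T^n$, such that
$$\int\cos(\alpha\cdot x)|u|^2\ge1-\frac1{8|S|}\qquad\text{for all }\alpha\in S.$$
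Choose $\varepsilon>0$ with $4\varepsilon\|\nabla u\|^2<1$, and let $\kappa\in(\varepsilon,2\varepsilon)^S$. Taking $t_\alpha=1/\kappa_\alpha$ and testing $h(t)$ on $u$, we get
$$\min G_\kappa\le\|\nabla u\|^2-\sum_\alpha\frac1{\kappa_\alpha}+\frac1{4\varepsilon}<-\sum_\alpha\frac1{\kappa_\alpha}+\frac1{2\varepsilon}.$$
On the other hand, if $t_\beta=0$ for some $\beta$, then
$$G_\kappa(t)\ge-\sum_{\alpha\ne\beta}\frac1{\kappa_\alpha}>-\sum_\alpha\frac1{\kappa_\alpha}+\frac1{2\varepsilon}.$$
So such a $t$ is not a minimum point.

**Step 2.** The function $\gamma(\kappa)=\min G_\kappa$ is concave, and hence differentiable almost everywhere in the cube $(\varepsilon,2\varepsilon)^S$. If $t$ minimizes $G_\kappa$, then for all $\kappa'$
$$\gamma(\kappa')\le\gamma(\kappa)+\sum_\alpha(\kappa'_\alpha-\kappa_\alpha)|t_\alpha|^2 .$$
At a point of differentiability this implies $|t_\alpha|^2=\partial\gamma/\partial\kappa_\alpha$. Thus all minimum points have the same moduli $r_\alpha$, which are positive by Step 1. By Lemma 4.1, the set of minimum points is $\mathcal O_r$.

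**Step 3.** Put $\mathcal M(\sigma)=\mu((\sqrt{\sigma_\alpha})_\alpha)$ for $\sigma\in(0,\infty)^S$. By Sard's theorem, we can choose $\kappa$ as in Step 2 so that, in addition, $-\kappa$ is a regular value of $\nabla\mathcal M$. The point $\sigma=(r_\alpha^2)$ minimizes $\kappa\cdot\sigma+\mathcal M(\sigma)$. Therefore $\nabla\mathcal M=-\kappa$ there, and the Hessian of $\mathcal M$ is positive definite at this point.

Consider $G_\kappa$ in the coordinates $t_\alpha=\sqrt{\sigma_\alpha}e^{i\theta_\alpha}$. By Lemma 4.1, $\partial_\theta G_\kappa=0$ at $\theta=0$ for every $\sigma$. Hence the Hessian of $G_\kappa$ at $t=r$ is block diagonal. Its $\sigma$-block is positive definite, and its $\theta$-block is described in Lemma 4.1. So its kernel is exactly the tangent space to $\mathcal O_r$. By invariance, the same holds along the whole orbit, and Taylor's formula gives the required estimate. $\square$

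### 4.4. Proof of Theorem 3.4

Choose $S$ as in Section 4.3, large enough that
$$P(z)=c_0+\operatorname{Re}\sum_{\alpha\in S}c_\alpha e^{i\alpha\cdot z},\qquad c_0\in\mathbb R^q,\quad c_\alpha\in\mathbb C^q .$$
Let $\kappa$ and $r$ be given by Lemma 4.2.

**Step 1.** We cut $Z$ out of the torus of minima. The real affine map
$$L(t)=c_0+\operatorname{Re}\sum_\alpha c_\alpha t_\alpha/r_\alpha$$
satisfies $L(t(z))=P(z)$. Put
$$E(t)=G_\kappa(t)+|L(t)|^2 .$$
Since $Z\ne\emptyset$, the minimum $E_*$ of $E$ equals $\min G_\kappa$, and it is attained exactly on $t(Z)$. For all $t$ and $z$ we have $|L(t)-P(z)|\le C|t-t(z)|$. Together with Lemma 4.2, this yields, near $\mathcal O_r$,
$$E(t)-E_*\asymp\min_z\big(|t-t(z)|^2+|P(z)|^2\big). \tag{4.5}$$
(For the lower bound, one takes $t(z)$ to be the point of $\mathcal O_r$ nearest to $t$.)

**Step 2.** We interpret $E$ as the lowest eigenvalue of a fiber operator. One has $E=Q+\mu$, where
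$$Q(t)=\sum_\alpha\kappa_\alpha|t_\alpha|^2+|L(t)|^2$$
is a real polynomial of degree two with positive definite quadratic part. Put $N_0=2|S|$. Completing the square, we find an invertible real affine map $T:\mathbb R^{N_0}\to\mathbb C^S$ and a constant $Q_0$ such that $Q(T\zeta)=|\zeta|^2+Q_0$.

The potential of $h(T\zeta)$ is affine in $\zeta$. It can thus be written as $U(x)-2\zeta\cdot a_0(x)$, where $U$ and $a_0:\mathbb T^n\to\mathbb R^{N_0}$ are real trigonometric polynomials. With $V=U-|a_0|^2+Q_0$, we conclude that $E(T\zeta)$ is the lowest eigenvalue of
$$-\Delta_x+|\zeta-a_0(x)|^2+V(x)\quad\text{on }\mathbb T^n . \tag{4.6}$$

**Step 3.** We trade the electric potential $V$ for additional components of the magnetic one. Write
$$V=V_0+\operatorname{Re}\sum_{j=1}^Jv_je^{i\beta_j\cdot x},\qquad V_0\in\mathbb R,\quad v_j\ne0,\quad\beta_j\in\mathbb Z^n,$$
and put
$$p_j(x)=\sqrt{|v_j|/2}\,\Big(1+\frac{v_j}{|v_j|}e^{i\beta_j\cdot x}\Big).$$
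The map $p=(p_j):\mathbb T^n\to\mathbb C^J$ satisfies $|p|^2=V+C_0$, where $C_0=\sum|v_j|-V_0$.

Fix a positive integer $\ell$ with $\ell^2\ge4\max|p|^2$, and introduce one more variable $x_0\in\mathbb T$. We define $H$ by (2.1), with $m=n+1$, $N=N_0+2J$, and
$$a(x_0,x)=\big(a_0(x),\ p(x)e^{i\ell x_0}\big)\in\mathbb R^{N_0}\times\mathbb C^J .$$
For $\eta=(\zeta,\tau)\in\mathbb R^{N_0}\times\mathbb C^J$, the operator $K(0,\eta)$ is the sum of (4.6), the constant $C_0+|\tau|^2$, and
$$-\partial_{x_0}^2-2\rho(x)\cos(\ell x_0-\varphi(x)),\qquad\text{where }\ \rho(x)e^{-i\varphi(x)}=\sum_j\bar\tau_jp_j(x). \tag{4.7}$$
Here $0\le\rho\le|\tau||p|$. For fixed $x$, the lowest eigenvalue of (4.7) equals $\ell^2\omega(\rho/\ell^2)$. By Lemma 2.2, it is at least $-2\rho^2/\ell^2\ge-|\tau|^2/2$. On functions independent of $x_0$, the quadratic form of (4.7) vanishes. Consequently,
$$E(T\zeta)+C_0+\tfrac12|\tau|^2\le e(\zeta,\tau)\le E(T\zeta)+C_0+|\tau|^2. \tag{4.8}$$

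**Step 4.** In the coordinates $k=(\xi,\zeta,\tau)$, put
$$\iota(z)=(0,\ T^{-1}t(z),\ 0).$$
The components of $\iota$ are trigonometric polynomials. Since $e_j\in S$, the functions $\cos z_j$ and $\sin z_j$ are affine functions of $\iota(z)$. Hence $\iota$ is an isomorphism onto an algebraic set.

By (4.8) and Lemma 2.1(b), we have $\lambda_*=E_*+C_0$, and $F(H)$ is the image of $\iota(Z)$. Choose $R$ so that $\iota(\mathbb T^n)\subset\{|\eta|<R\}$, and then choose $\Lambda$ as in Lemma 2.1(c). This gives statements (a) and (c).

Finally, Lemma 2.1(a) and (4.8) show that near $\iota(\mathbb T^n)$
$$\lambda_1(k)-\lambda_*\asymp|\xi|^2+|\tau|^2+E(T\zeta)-E_* .$$
Since $T$ is bi-Lipschitz, (3.1) follows from (4.5). $\square$

### 4.5. Proofs of Theorem 3.5 and Corollary 3.6

Statement (a) of Theorem 3.5 is a combination of Lemma 2.3 and Theorem 3.4.

For the remaining claims, write $k=\iota(z)+w$ in a tubular neighborhood of $\iota(\mathbb T^n)$, where $\iota(z)$ is the point nearest to $k$. For every $z'$ we have
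$$|w|\le|k-\iota(z')|,\qquad|\iota(z)-\iota(z')|\le2|k-\iota(z')|.$$
Since $P$ and $\iota^{-1}$ are Lipschitz, (3.1) becomes
$$\lambda_1(k)-\lambda_*\asymp|w|^2+|P(z)|^2. \tag{4.9}$$

The Nash–Tognoli theorem [BCR, Section 14.1] states that every closed smooth manifold is diffeomorphic to a non-singular real algebraic set. By Lemma 2.3, we may take this set to be $Z\subset\mathbb T^n$; non-singularity is preserved by isomorphisms. Let the components of $P$ generate the ideal of $Z$. Then $\ker dP=TZ$ along $Z$, and so $|P(z)|\asymp\operatorname{dist}(z,Z)$. Now (4.9) proves (b).

For small $\varepsilon$, only the first band and only the tubular neighborhood contribute to $\mathcal N(\lambda_*+\varepsilon)$, by Theorem 3.4(a),(c). Integrating over the $(d-n)$-dimensional normal variable $w$ and using (4.9), we obtain Corollary 3.6. $\square$

## 5. Specific examples

**Example 5.1.** For $H_b$ with $b>1/\sqrt2$, Theorem 3.1 gives $\mathcal N(\lambda_*+\varepsilon)\asymp\varepsilon$. This is the two-dimensional rate, although the operator acts in $\mathbb R^3$. Sums of copies of $H_b$ in separate groups of variables produce Fermi surfaces that are tori of dimension $[d/3]$.

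**Example 5.2.** Let $n=3$ and $P=\cos z_1+\cos z_2+\cos z_3-c$. The Fermi surface of the corresponding operator is a sphere for $c=2$, and a surface of genus three for $c=0$.

**Example 5.3.** Let $n=1$ and $P=(1-\cos z)^j$. The bottom of the spectrum is attained at a single quasimomentum, but the band function vanishes to order $4j$ along the curve $\iota(\mathbb T)$. One has
$$\mathcal N(\lambda_*+\varepsilon)\asymp\varepsilon^{\frac{d-1}2+\frac1{4j}} .$$
So the degeneracy discovered in [S1] can have arbitrarily high order, if the dimension is allowed to grow.

**Example 5.4.** Let $n=2$ and $P=\sin z_1\sin z_2$. The Fermi surface consists of four circles with four crossings. Here $v(\varepsilon)\asymp\varepsilon^{1/2}\log(1/\varepsilon)$, and thus
$$\mathcal N(\lambda_*+\varepsilon)\asymp\varepsilon^{(d-1)/2}\log(1/\varepsilon).$$
The density of states at the edge need not obey a power law.

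## 6. Auxiliary statements and proofs of technical lemmas

### 6.1. Proof of Lemma 2.2

The lemma amounts to a comparison of longitudinal and transverse correlations for a plane rotator. Inequalities of this kind are known in statistical mechanics (see F. Dunlop [D]). We give a direct proof, based on J. Ginibre's method of duplicate variables [G].

**Step 1.** Let $h=-\partial_x^2-2s\cos x$, let $\psi$ be its (even) ground state, and put $\langle f\rangle=\int f\psi^2$. For a smooth real function $f$, define
$$c_f(\tau)=\big((f-\langle f\rangle)\psi,\ e^{-\tau(h-\omega)}(f-\langle f\rangle)\psi\big),\qquad\chi_f=\int_0^\infty c_f(\tau)\,d\tau .$$
The formulas of first and second order perturbation theory read
$$\omega'=-2\langle\cos\rangle,\qquad\omega''=-8\chi_{\cos}.$$
At $s=0$ we have $\omega=0$ and $\chi_{\cos}=1/2$, whence $g(0)=0$ and $g'(0)=-2$.

Let $s>0$. Differentiating the eigenvalue equation in $x$ gives $(h-\omega)\psi'=-2s\psi\sin x$. Therefore
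$$\chi_{\sin}=-\frac1{2s}\int\psi\psi'\sin x=\frac{\langle\cos\rangle}{4s}.$$
In particular, $\langle\cos\rangle>0$, and
$$4s^2g''(s^2)=\omega''-\omega'/s=8(\chi_{\sin}-\chi_{\cos}). \tag{6.1}$$

**Step 2.** We show that $c_{\sin}\ge c_{\cos}$. The substitution $x=\varphi+\theta$, $x'=\varphi-\theta$ preserves the Haar measure of $\mathbb T^2$. It intertwines $h_x+h_{x'}-2\omega$ with
$$\mathcal L=-\tfrac12(\partial_\varphi^2+\partial_\theta^2)-4s\cos\varphi\cos\theta-2\omega .$$
The function $\Psi=\psi(x)\psi(x')$ is positive and $\mathcal L\Psi=0$, so $\Psi$ is the ground state of $\mathcal L$. We have
$$\sin x+\sin x'=2\sin\varphi\cos\theta,\qquad\cos x-\cos x'=-2\sin\varphi\sin\theta .$$
The values of the quadratic form of $e^{-\tau\mathcal L}$ on these two functions multiplied by $\Psi$ are $2c_{\sin}(\tau)$ and $2c_{\cos}(\tau)$. It follows that
$$c_{\sin}(\tau)-c_{\cos}(\tau)=2\operatorname{Re}\int_{\mathbb T^2}w\,e^{-\tau\mathcal L}w,\qquad w=e^{i\theta}\Psi\sin\varphi. \tag{6.2}$$
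Note that there is no complex conjugation in (6.2).

For $\epsilon=0,1$, let $\mathcal K_\epsilon\subset L^2(\mathbb T^2)$ be the closed convex cone generated by the functions
$$e^{il\theta}\sin^\epsilon\varphi\,\cos^j\varphi,\qquad j\ge0,\quad l\in\mathbb Z.$$
Multiplication by $\cos\varphi\cos\theta$ preserves both cones. Furthermore,
$$\partial_\varphi^2(\sin^\epsilon\varphi\cos^j\varphi)=j(j-1)\sin^\epsilon\varphi\cos^{j-2}\varphi-(j+\epsilon)^2\sin^\epsilon\varphi\cos^j\varphi .$$
So the Laplacian acts on invariant finite dimensional spans of generators by matrices with non-negative off-diagonal entries. Hence the heat semigroup preserves the cones. By the Trotter product formula, so does $e^{-\tau\mathcal L}$.

Since $1\in\mathcal K_0$ and $e^{-\tau\mathcal L}1\to(1,\Psi)\Psi$ as $\tau\to\infty$, we get $\Psi\in\mathcal K_0$. Thus $w$ and $e^{-\tau\mathcal L}w$ belong to $\mathcal K_1$. The integral of the product of any two generators of $\mathcal K_1$ is non-negative, and so (6.2) is non-negative.

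**Step 3.** Suppose that $c_{\sin}\equiv c_{\cos}$. The values at $\tau=0$ give $\langle\sin^2\rangle=\langle\cos^2\rangle-\langle\cos\rangle^2$. Since $-c_f'(0)=\langle(f')^2\rangle$, the derivatives give $\langle\cos^2\rangle=\langle\sin^2\rangle$. Then $\langle\cos\rangle=0$, contrary to Step 1.

Therefore $\chi_{\sin}>\chi_{\cos}$, and (6.1) shows that $g''>0$ on $(0,\infty)$. The inequality $\omega(s)\ge-2s^2$ says that the convex function $g$ lies above its tangent at the origin. $\square$

### 6.2. Proof of Lemma 2.3

**Step 1.** We move the set into a sphere. Let $Y=\{f=0\}\subset\mathbb R^p$ be compact, and choose $R$ with $R^2-|s|^2>0$ on $Y$.

Schmüdgen's theorem [Sc], in the case of one inequality, states the following: a polynomial that is strictly positive on a compact set $\{\phi\ge0\}$, where $\phi$ is a polynomial, equals $\sigma_0+\sigma_1\phi$ with $\sigma_0,\sigma_1$ sums of squares of polynomials. Taking $\phi=-f^2$, we obtain polynomials $g_j$ such that
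$$R^2-|s|^2=\sum_jg_j(s)^2\quad\text{on }Y.$$
The map $s\mapsto R^{-1}(s,g_1(s),g_2(s),\dots)$ is an isomorphism of $Y$ onto an algebraic subset $Y_1$ of a unit sphere $\Sigma\subset\mathbb R^l$.

**Step 2.** We embed the sphere into a product of projective lines. Put $n=l+l^2$ and
$$\Phi(y)=\Big((y_i)_i,\ \Big(\frac{y_i+2}{y_j+2}\Big)_{i,j}\Big).$$
Let $\Sigma_{\mathbb C}$ be the complex quadric $\sum y_i^2=1$ with the hyperplanes $y_j=-2$ removed. The set $\Phi(\Sigma_{\mathbb C})$ is constructible. Hence its closure $X$ in $\mathbb P^1(\mathbb C)^n$, taken in the usual topology, is a projective variety.

We claim that the set of real points of $X$ is $\Phi(\Sigma)$. Let $\Phi(y^{(\nu)})$ converge to a real point. If the sequence $y^{(\nu)}$ is bounded, it converges to a point of $\Sigma$, and we are done. Otherwise, after passing to a subsequence, some coordinate $y^{(\nu)}_j$ has the largest modulus and tends to infinity, while $y^{(\nu)}/y_j^{(\nu)}$ converges to a vector $u$. Then $u_j=1$ and $\sum u_i^2=0$. But
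$$u_i=\lim\frac{y_i^{(\nu)}+2}{y_j^{(\nu)}+2}$$
is real for every $i$, which is a contradiction.

**Step 3.** By Step 2, $\Phi(\Sigma)$ is the common zero set in $\mathbb P^1(\mathbb R)^n$ of finitely many real multihomogeneous polynomials. All its points have finite coordinates. So $\Phi(Y_1)$ is cut out by adding the multihomogenized equations of $Y_1$.

Identify $\mathbb T$ with $\mathbb P^1(\mathbb R)$ by $z\mapsto[\sin(z/2):\cos(z/2)]$. The squares of our equations then become trigonometric polynomials on $\mathbb T^n$. It remains to note that $\Phi$ is an isomorphism of $\Sigma$ onto its image, and that $\tan(z/2)=\sin z/(1+\cos z)$ is a regular function with a regular inverse on $\mathbb T\setminus\{\pi\}$. $\square$

## 7. Final remarks

- The question is settled here for the class (1.1) treated in [FK]. We do not decide whether, for $d\geq 3$, an internal gap edge of a purely electric operator $-\Delta+V$ can be attained on an infinite set. Our method cannot reach this case: the spectrum of an operator of the form (2.1) is a half-line, and without a magnetic field the bottom is described by [KS].
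- The constructions rely on exact continuous symmetries. They do not contradict the expectation, confirmed for electric potentials in [TY], that spectral edges are generically non-degenerate.
- Some lower bound on the field is unavoidable in Theorem 3.1, in view of [S2].
- The dimension $d$ in Theorem 3.4 grows with the number of frequencies of $P$, and we have not tried to optimize it. It would be interesting to know which sets occur for $d=3$, and whether $\dim F(H)$ can exceed $[d/3]$ for a magnetic Laplacian in $\mathbb R^d$.
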